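\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\PH}{PH}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}

\title{Pathological center foliations are typical}
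\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider volume preserving partially hyperbolic $C^2$ diffeomorphisms of a closed manifold, with center of any dimension. We prove that for a $C^1$-open and dense set of them there is a set of full volume whose intersection with every center leaf has less than full Hausdorff dimension. This establishes, in the $C^1$ topology, the conjecture of Hirayama and Pesin that center foliations are typically not absolutely continuous.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a closed connected Riemannian manifold $M$. A continuous $Df$-invariant splitting $TM=E_1\oplus\dots\oplus E_k$ is \emph{dominated} if there is $\ell\geq1$ such that
$$\|Df^\ell v\|\leq \tfrac12\|Df^\ell w\|$$
whenever $v\in E_i(x)$ and $w\in E_j(x)$ are unit vectors with $i<j$. One calls $f$ \emph{partially hyperbolic} when it has a dominated splitting into three non-zero bundles
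$$TM=E^s\oplus E^c\oplus E^u$$
with $E^s$ uniformly contracted and $E^u$ uniformly expanded. We put $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$.

All our diffeomorphisms will preserve the normalized volume $m$. We write $\Diff^r_m(M)$ for those of class $C^r$, and $\PH^r_m(M)$ for the partially hyperbolic ones whose three bundles have some dimensions fixed in advance. These spaces always carry the $C^1$ topology.

A foliation with $C^1$ leaves is \emph{absolutely continuous} if the conditional measures of $m$ on its plaques are absolutely continuous with respect to the volume of the leaves. The stable and unstable foliations of a $C^2$ diffeomorphism have this property, on which much of smooth ergodic theory rests. A \emph{center foliation}, meaning one tangent to $E^c$, may lack it. Katok found an example in which a set of full volume meets each leaf in a null set (see \cite{Mi97}), and Shub and Wilkinson \cite{SW00} showed that this can persist under perturbation. Hirayama and Pesin \cite{HP07} proposed that it is the rule; see also \cite{SX09,Go12}.

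\begin{conj}
For a generic volume preserving partially hyperbolic diffeomorphism the center foliation, when it exists, is not absolutely continuous.
\end{conj}

The previous results that we know of need information about the global geometry of center leaves. If the leaves are compact, an argument going back to Ma\~n\'e excludes absolute continuity when the center Lyapunov exponents have non-zero sum \cite{SW00,HP07}, and the sum can be made non-zero by a $C^1$ perturbation \cite{BB03}. Finer statements are available for compact leaves and near time-one maps of geodesic flows \cite{RW01,AVW15,AVW22}. Saghin and Xia \cite{SX09} compared the exponents with a homological growth rate of the leaves, and obtained open sets of examples near linear maps of tori. Gogolev \cite{Go12} proved the conjecture for partially hyperbolic Anosov diffeomorphisms of $\TT^3$, where he even obtained $C^r$ density.

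Here we prove the conjecture in the $C^1$ topology. Nothing is assumed about the manifold, the dimension of the center, the shape of its leaves, or the persistence of the foliation under perturbation.

Since $E^c$ need not integrate to a foliation, it is convenient to state the result in terms of bundles. Given a continuous subbundle $H\subset TM$, an \emph{$H$-leaf} is a connected boundaryless $C^1$ immersed submanifold $L$, with tangent spaces given by $H$, which is complete for the induced metric. Every leaf of a foliation tangent to $H$, invariant or not, is an $H$-leaf. So is every leaf of a branching foliation tangent to $H$. We denote Hausdorff dimension by $\HD$.

\begin{definition}[Pathological bundle]
A Borel set $Z\subset M$ is \emph{thin along $H$} if there is $\beta>0$ such that
$$\HD(Z\cap L)\leq \dim H-\beta$$
for every $H$-leaf $L$. The bundle $H$ is \emph{pathological} if some set of full volume is thin along $H$.
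\end{definition}

If a set of positive volume is thin along $H$, then no foliation tangent to $H$ is absolutely continuous. If $H$ is pathological, almost all the conditional measures along such a foliation are singular. Our main result is the following.

\begin{thmA}
For every $r>1$ there is a $C^1$-open and $C^1$-dense subset of $\PH^r_m(M)$ whose elements satisfy:
\begin{enumerate}
\item The bundle $E^c$ is pathological. In particular, no center foliation is absolutely continuous.
\item The bundle $E^{cs}$ is pathological unless all center exponents are negative almost everywhere, and $E^{cu}$ is pathological unless they are all positive almost everywhere.
\end{enumerate}
For $r=1$ the same conclusions hold on a residual subset.
\end{thmA}

Absolute continuity also fails on an open and dense set when $r=1$, and this is true for the middle bundle of any dominated splitting. That version is Theorem A$'$ in Section~\ref{s.dominated}. We do not obtain density in the $C^r$ topology; the role of the hypotheses is discussed in \S\ref{ss.assumptions}.

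Part of our argument resembles the way in which Espitia, Martinchich and Potrie \cite{EMP24} exploit a \emph{quasi-isometric center action}, that is, the property that all iterates of a small center ball have bounded diameter in their leaves. Their volume versus length argument \cite[\S4]{EMP24} rests on the fact that such a bounded region has no room for an object that grows exponentially. For compact leaves this is also the principle behind Ma\~n\'e's argument. A general diffeomorphism $g$ does not act quasi-isometrically, but its center leaves can be cut into pieces on which it does so up to a given time. We show that the number of pieces is controlled by the derivative of a nearby diffeomorphism $f$, with an error that depends only on the $C^0$ distance from $f$ to $g$. On the other hand, the exponents can be raised by a definite amount while this distance tends to zero (Theorem~\ref{thm.perturb}, proved in the appendix). After such a perturbation the center Jacobian outgrows the room available.

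\section{Some background}\label{s.prelim}

We use the following standard facts \cite[Appendix B]{BDV05}. A dominated splitting of $f$ is determined by the dimensions of its bundles $E_i$. Every $g$ that is $C^1$-close to $f$ has a dominated splitting with the same dimensions, whose bundles $E_i^g$ vary continuously with $g$. Finally, the non-zero intersections of the bundles of two dominated splittings form a dominated splitting which refines both.

Let $E$ be a continuous invariant bundle for $f\in\Diff^1_m(M)$, and let $\lambda_i(x)$ be the Lyapunov exponents along $E$, listed with multiplicity. Define
$$\Lambda(f,E)=\int\log\Jac(Df|_E)\,dm=\int\sum_i\lambda_i\,dm,\qquad
\Lambda^+(f,E)=\int\sum_i\max\{\lambda_i,0\}\,dm .$$
The first quantity is additive under direct sums. If $E$ is a bundle of a dominated splitting, then $g\mapsto\Lambda(g,E^g)$ is continuous.

The maps that we perturb come from the next theorem.

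\begin{thm}[Avila--Crovisier--Wilkinson {\cite[Theorem B]{ACW16}}]\label{thm.ACW}
There is a residual set $\cR\subset\Diff^1_m(M)$ such that each $f\in\cR$ satisfies one of the following. Either all Lyapunov exponents of $f$ vanish almost everywhere, or $f$ is ergodic and has a dominated splitting $TM=E^-\oplus E^+$ with exponents almost everywhere negative along $E^-$ and positive along $E^+$.
\end{thm}

The first option is impossible if $f$ has a non-trivial dominated splitting. To pass to smooth maps, and from positive to full volume, we need two more results.

\begin{thm}[Avila \cite{Av10}; Avila--Crovisier--Wilkinson {\cite[Theorem A$'$]{ACW21}}]\label{thm.smooth}
The set $\Diff^\infty_m(M)$ is $C^1$-dense in $\Diff^1_m(M)$. For every $r>1$, a $C^1$-open and $C^1$-dense subset of $\PH^r_m(M)$ consists of ergodic diffeomorphisms.
\end{thm}

The proof of Theorem A has two steps. Both concern a map $f\in\Diff^1_m(M)$ with a dominated splitting
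\begin{equation}\label{eq.split}
TM=E_1\oplus E_2\oplus E_3\oplus E_4,\qquad E_3\neq0,\quad E_4\neq0,
\end{equation}
where $E_1$ and $E_2$ are allowed to be zero. We set $H=E_2\oplus E_3$ and $H^g=E_2^g\oplus E_3^g$. In the main application $H$ is the center bundle, and $E_3$ is the part of it with positive exponents.

The first step, carried out in Section~\ref{s.pieces}, is a criterion for the existence of thin sets.

\begin{thm}\label{thm.criterion}
Let $f$ be as in \eqref{eq.split}. There is a neighborhood $\U$ of $f$ in $\Diff^1_m(M)$ such that for every $\eps>0$ there is $\sigma>0$ with the following property. If $g\in\U$ satisfies
$$d_{C^0}(f,g)<\sigma\qquad\text{and}\qquad\Lambda(g,E_3^g)>\Lambda^+(f,H)+\eps,$$
then some $g$-invariant set of positive volume is thin along $H^g$.
\end{thm}

The closest statement in the literature is the criterion of Saghin and Xia \cite{SX09}, in which the role of $\Lambda^+(f,H)$ is played by the volume growth of the leaves. Our criterion is also related to Yang's upper semicontinuity of the entropy along expanding foliations \cite{Ya21}. It is essential for us that $\U$ does not depend on $\eps$, because this allows the hypotheses to be met. That is the second step.

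\begin{thm}\label{thm.perturb}
Let $f$ be as in \eqref{eq.split}, and suppose that $f$ has a non-periodic point. For every neighborhood $\V$ of $f$ in $\Diff^1_m(M)$ there is $\eps>0$ such that for every $\sigma>0$ some $g\in\V$ satisfies
$$d_{C^0}(f,g)<\sigma\qquad\text{and}\qquad\Lambda(g,E_3^g)>\Lambda(f,E_3)+\eps .$$
\end{thm}

This is a variant of the perturbation of Baraviera and Bonatti \cite{BB03} in which the gain does not depend on the $C^0$ size. Its proof is in Appendix~\ref{appendix}.

\section{Quasi-isometric pieces of center leaves}\label{s.pieces}

\subsection{Proof of Theorem \ref{thm.criterion}}

Fix $f$ as in \eqref{eq.split}, and put $c=\dim H$ and $k=\dim E_3$. Tangent vectors are always decomposed as $v=v_1+v_2+v_3+v_4$ according to the splitting of $f$. Define
$$\pi v=v_2+v_3,\qquad \cC=\{v\in TM:\ \|v_1+v_2\|\leq\|v_3+v_4\|\}.$$
The projection $\pi$ commutes with $Df$. For points $y,z$ close to $p\in M$ we write
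$$[y,z]_p=\exp_p^{-1}(z)-\exp_p^{-1}(y),\qquad \psi_p(y)=\pi\big(\exp_p^{-1}(y)\big).$$

If $L$ is an $H^g$-leaf, then $d_L$ and $\vol_L$ stand for its intrinsic distance and volume, and $L_t(x)$ for its open ball of radius $t$ about $x$. Each image $g^n(L)$, $n\in\mathbb Z$, is again an $H^g$-leaf.

We begin by choosing $\U$, together with a scale at which the geometry is the same for all $g\in\U$.

\begin{lemma}\label{lem.uniform}
There are $\ell\geq1$, $K\geq2$, $\rho>0$ and an open neighborhood $\U$ of $f$ with the following properties. Each map $\exp_p^{-1}$ is $2$-bi-Lipschitz on $B(p,10\rho)$. For $g\in\U$, the derivative $Dg$ and all projections associated with the splitting $\bigoplus E_i^g$ have norm at most $K$. Moreover:
\begin{enumerate}[(a)]
\item Let $L$ be an $H^g$-leaf, $x\in L$ and $d(p,x)<\rho$. For $y,z\in L_\rho(x)$, the vector $v=[y,z]_p$ satisfies
$$\tfrac12 d_L(y,z)\leq\|v\|\leq2d_L(y,z),\qquad \|v_1\|+\|v_4\|\leq\tfrac1{10}\|v\|.$$
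In particular $\psi_p$ is $3$-bi-Lipschitz on $L_\rho(x)$. Also, $\vol_L(L_t(x))\geq t^c/K$ for $t\leq\rho$.
\item If $d(p,y)<\rho$ and $E_2\neq0$, then $D\exp_p^{-1}(E_2^g(y))$ makes an angle at least $1/K$ with the subspace $\{v_2=0\}$ of $T_pM$.
\item If $y,z\in B(p,\rho)$ and $[y,z]_p\in\cC$, then $[g^\ell y,g^\ell z]_{g^\ell p}\in\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha>0$ be small. Take $\rho$ and $\U$ so small that on each ball $B(p,10\rho)$, read in the chart $\exp_p^{-1}$, the metric is $(1+\alpha)$-bi-Lipschitz to the Euclidean one and every $E_i^g$ is $\alpha$-close to the constant subspace $E_i(p)$. For large $K$ this gives (b) and the assertions preceding (a).

In the situation of (a), the orthogonal projection onto $H(p)$ restricts to a local diffeomorphism on the part of $L$ lying in the chart, and it changes lengths by a factor close to $1$. Let $D\subset H(p)$ be the ball of radius $2\rho$ about the projection of $x$. As $L$ is complete, the radii of $D$ lift to paths in $L$ starting at $x$. These lifts form the graph of a $C^1$ map $D\to H(p)^\perp$ with derivative $O(\alpha)$. By uniqueness of lifts the graph contains $L_\rho(x)$. Since $D$ is convex, the secants of the graph make an angle $O(\alpha)$ with $H(p)$. All of (a) follows if $\alpha$ is small enough.

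For (c), use domination to fix $\ell$ such that the compact set $\{Df^\ell v: v\in\cC,\ \|v\|=1\}$ is contained in the interior of $\cC\subset TM$. Let $v=[y,z]_p\neq0$. Apply the mean value inequality to $\exp_{g^\ell p}^{-1}\circ g^\ell\circ\exp_p$. It shows that the distance in $TM$ between $[g^\ell y,g^\ell z]_{g^\ell p}/\|v\|$ and $Df^\ell v/\|v\|$ tends to zero, uniformly, as $\rho\to0$ and $g\to f$. So (c) holds after shrinking $\rho$ and $\U$.
\end{proof}

These choices are now fixed. The letters $C,C_0,C_1$ denote constants that depend only on them and on $f$, and $C$ may change from line to line. For $g\in\U$ put
$$J_n(y)=\Jac\big(Dg^n|_{E_3^g(y)}\big).$$

A Borel subset $Q$ of an $H^g$-leaf $L$ is an \emph{$n$-piece} if $g^i(Q)$ has diameter less than $\rho$ in $g^i(L)$ for all $0\leq i\leq n$. In other words, $g$ acts quasi-isometrically on $Q$ up to time $n$. The next lemma says that a piece leaves no room for growth along $E_3$. The slicing in its proof is in the style of Ma\~n\'e's proof of Pesin's formula \cite{Ma81}.

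\begin{lemma}\label{lem.piece}
There is $C_0$ such that for every $g\in\U$, every positive multiple $n$ of $\ell$ and every $n$-piece $Q$ of an $H^g$-leaf $L$,
$$\int_Q J_n\,d\vol_L\leq C_0 .$$
\end{lemma}

\begin{proof}
Take $p\in Q$ and put $q=g^n(p)$ and $L'=g^n(L)$. By Lemma~\ref{lem.uniform}(a), the map $\psi_p$ is a $3$-bi-Lipschitz $C^1$ chart on $L_\rho(p)\supset Q$. It cuts $L_\rho(p)$ into the $k$-dimensional $C^1$ submanifolds
$$\Delta_a=\{y\in L_\rho(p):\ \psi_p(y)\in a+E_3(p)\},\qquad a\in E_2(p),\quad \|a\|\leq K\rho .$$
By Fubini's theorem it is enough to bound the integral of $J_n$ over $\Delta_a\cap Q$, with respect to $k$-dimensional volume, by a constant.

We first bound the volume of $g^n(\Delta_a\cap Q)$. Let $y,z\in\Delta_a\cap Q$ and $v=[y,z]_p$. Then $v_2=0$ and $\|v_1\|\leq\|v\|/10$, so $v\in\cC$. Because $Q$ is an $n$-piece, we can apply Lemma~\ref{lem.uniform}(c) $n/\ell$ times. It gives $w=[g^ny,g^nz]_q\in\cC$. Using Lemma~\ref{lem.uniform}(a) in the leaf $L'$ we find
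$$\|w\|\leq2\|w_3+w_4\|\leq2\|w_3\|+\tfrac15\|w\|,$$
and therefore
$$d_{L'}(g^ny,g^nz)\leq2\|w\|\leq5\|w_3\| .$$
Thus the $E_3(q)$-component of $\exp_q^{-1}$ is injective on $g^n(\Delta_a\cap Q)$, with a $5$-Lipschitz inverse. Its image lies in the ball of radius $K\rho$ in $E_3(q)$. Hence $g^n(\Delta_a\cap Q)$ has $k$-dimensional volume at most $C$, that is,
\begin{equation}\label{eq.slice}
\int_{\Delta_a\cap Q}\Jac\big(Dg^n|_{T_y\Delta_a}\big)\,dy\leq C .
\end{equation}

It remains to compare this Jacobian with $J_n$. Let $V=T_y\Delta_a\subset H^g(y)$, and let $\Pi$ be the projection onto $E_3^g$ along the other bundles of $g$. For $v\in V$ we have $v-\Pi v\in E_2^g(y)$, so Lemma~\ref{lem.uniform}(b) gives $\|\Pi v\|\geq\|v\|/C$. In particular $\Jac(\Pi|_V)\geq1/C$. As $\Pi$ commutes with $Dg^n$,
$$J_n(y)\,\Jac(\Pi|_V)=\Jac(\Pi\circ Dg^n|_V)\leq K^k\Jac(Dg^n|_V).$$
Together with \eqref{eq.slice}, this proves the lemma.
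\end{proof}

Next we count pieces. Let $s_1(x),\dots,s_c(x)$ be the singular values of $Df^N|_{H(x)}$, and define the continuous function
$$\varphi_N(x)=\sum_{i=1}^c\max\{\log s_i(x),0\}.$$
By Oseledets' theorem and dominated convergence,
\begin{equation}\label{eq.limit}
\lim_{N\to\infty}\frac1N\int\varphi_N\,dm=\Lambda^+(f,H).
\end{equation}
The following lemma is the covering estimate from Ruelle's inequality \cite{Ru78}, with one difference: the balls are iterated by $g$, while the bound involves only the derivative of $f$.

\begin{lemma}\label{lem.cover}
There is $C_1$ such that the following holds for every $N\geq1$ and every $\delta>0$ small enough in terms of $N$. Suppose $g\in\U$ and $d_{C^0}(f^N,g^N)<\delta$. Then for every $H^g$-leaf $L$ and every $x\in L$, the set $g^N(L_\delta(x))$ can be covered by at most $C_1e^{\varphi_N(x)}$ balls of radius $\delta$ of the leaf $g^N(L)$.
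\end{lemma}

\begin{proof}
Take $\delta$ so small that $2K^N\delta<\rho$ and
$$\big\|\exp_{f^Nx}^{-1}\big(f^N(\exp_xv)\big)-Df^Nv\big\|\leq\delta\qquad\text{for all }v\in T_xM\text{ with }\|v\|\leq\delta .$$
These conditions do not involve $g$.

Put $L'=g^N(L)$ and $q=f^N(x)$. Let $S$ be a maximal subset of $g^N(L_\delta(x))$ whose points are at mutual distance at least $\delta$ in $L'$. The balls $L'_\delta(z)$ with $z\in S$ cover $g^N(L_\delta(x))$, so we have to count the points of $S$. We have $S\subset L'_\rho(g^Nx)$ and $d(q,g^Nx)<\rho$. By Lemma~\ref{lem.uniform}(a), their images under $\psi_q$ are at mutual distance at least $\delta/3$.

Let $y\in L_\delta(x)$ and $v=\exp_x^{-1}(y)$. Since $d(g^Ny,f^Ny)<\delta$, we have $\|\exp_q^{-1}(g^Ny)-Df^Nv\|\leq3\delta$. Applying $\pi$, which commutes with $Df^N$, we get
$$\|\psi_q(g^Ny)-Df^N(\pi v)\|\leq3K\delta,\qquad \pi v\in H(x),\quad\|\pi v\|\leq K\delta .$$
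So $\psi_q(S)$ lies within distance $3K\delta$ of an ellipsoid in $H(q)$ with semi-axes $K\delta s_i(x)$. It is therefore contained in a rectangular box with sides $8K\delta\max\{s_i(x),1\}$. A $\delta/3$-separated subset of this box has at most $C_1\prod_i\max\{s_i(x),1\}$ points, where $C_1$ depends only on $K$ and $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.criterion}]
Let $\eps>0$. By \eqref{eq.limit} there is a multiple $N$ of $\ell$ such that, with $a=N\eps/4$,
\begin{equation}\label{eq.N}
\int\varphi_N\,dm<N\Lambda^+(f,H)+a\qquad\text{and}\qquad eC_1\leq e^{a}.
\end{equation}
Choose $\delta$ so that Lemma~\ref{lem.cover} applies, $2K^N\delta<\rho$, and $|\varphi_N(x)-\varphi_N(y)|\leq1$ whenever $d(x,y)<\delta$. Set $\sigma=K^{-N}\delta$.

Let $g$ be as in the statement. Then $d_{C^0}(f^N,g^N)\leq(1+K+\dots+K^{N-1})\sigma<\delta$. Consider the continuous function $\theta=\log J_N-\varphi_N$ and its sums
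$$\theta_n(y)=\sum_{j=0}^{n-1}\theta(g^{jN}y)=\log J_{nN}(y)-\sum_{j=0}^{n-1}\varphi_N(g^{jN}y).$$
By \eqref{eq.N} and the hypothesis on $g$,
$$\int\theta\,dm=N\Lambda(g,E_3^g)-\int\varphi_N\,dm>3a .$$
Birkhoff's theorem then shows that the $g^N$-invariant Borel set
$$Z_0=\Big\{y\in M:\ \liminf_{n\to\infty}\tfrac1n\theta_n(y)>3a\Big\}$$
has positive volume. We will show that it is thin along $H^g$.

Fix an $H^g$-leaf $L$ and a point $x_0\in L$, and write $L^j=g^{jN}(L)$. We claim that
\begin{equation}\label{eq.main}
\int_{L_\delta(x_0)}e^{\theta_n}\,d\vol_L\leq C_0e^{an}\qquad\text{for every }n\geq1 .
\end{equation}
For each $x\in L^j$, Lemma~\ref{lem.cover} provides a set $S_j(x)\subset L^{j+1}$ of at most $C_1e^{\varphi_N(x)}$ points whose $\delta$-balls cover $g^N(L^j_\delta(x))$. Let $\Omega_n$ be the set of sequences $\omega=(x_0,x_1,\dots,x_n)$ that start at the given point $x_0$ and satisfy $x_{j+1}\in S_j(x_j)$. Put $\Phi(\omega)=\sum_{j<n}\varphi_N(x_j)$. Summing first over $x_n$, then over $x_{n-1}$, and so on, gives
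\begin{equation}\label{eq.count}
\sum_{\omega\in\Omega_n}e^{-\Phi(\omega)}\leq C_1^n .
\end{equation}
The sets
$$Q_\omega=\{y\in L:\ g^{jN}y\in L^j_\delta(x_j)\text{ for }0\leq j\leq n\},\qquad\omega\in\Omega_n,$$
cover $L_\delta(x_0)$. Each of them is an $nN$-piece, because $2K^N\delta<\rho$. On $Q_\omega$ the choice of $\delta$ gives $e^{\theta_n}\leq e^{n-\Phi(\omega)}J_{nN}$. By Lemma~\ref{lem.piece} and \eqref{eq.count}, the integral in \eqref{eq.main} is at most $C_0(eC_1)^n$. The claim follows from \eqref{eq.N}.

By Markov's inequality, \eqref{eq.main} implies
\begin{equation}\label{eq.markov}
\vol_L\{y\in L_\delta(x_0):\ \theta_n(y)\geq2an\}\leq C_0e^{-an}.
\end{equation}
We turn this into a bound on dimension. Choose $0<\eta<\delta/2$ such that $|\theta(y)-\theta(z)|\leq a$ when $d(y,z)<\eta$, and set
$$r_n=\eta K^{-nN},\qquad Y_n=\{y\in L_{\delta/2}(x_0):\ \theta_n(y)\geq3an\}.$$
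If $y\in Y_n$, the ball $L_{r_n}(y)$ is contained in the set appearing in \eqref{eq.markov}, and it has volume at least $r_n^c/K$. Taking a maximal $2r_n$-separated subset of $Y_n$, we see that $Y_n$ is covered by at most $KC_0e^{-an}r_n^{-c}$ balls of radius $2r_n$.

Let $\beta=\eps/(8\log K)$. Note that $\beta<c$, since $\eps<\Lambda(g,E_3^g)\leq c\log K$. As $r_n^{-\beta}=\eta^{-\beta}e^{an/2}$, we have
$$\sum_{n\geq1}e^{-an}r_n^{-c}\,(4r_n)^{c-\beta}<\infty .$$
For every $n_0$, the set $Z_0\cap L_{\delta/2}(x_0)$ is contained in $\bigcup_{n\geq n_0}Y_n$. Hence its $(c-\beta)$-dimensional Hausdorff measure is zero. Countably many balls of radius $\delta/2$ cover $L$, so $\HD(Z_0\cap L)\leq c-\beta$.

Finally, the set $Z=\bigcup_{i=0}^{N-1}g^i(Z_0)$ is $g$-invariant and has positive volume. It satisfies the same bound on every $H^g$-leaf, because $g$ permutes these leaves by bi-Lipschitz maps.
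\end{proof}

\subsection{Proof of Theorem A}

The criterion and the perturbation fit together when $E_3$ carries exactly the expansion of $H$.

\begin{prop}\label{prop.local}
Let $f$ be ergodic and as in \eqref{eq.split}. Suppose that its exponents are negative along $E_2$ and positive along $E_3$. Then every neighborhood of $f$ in $\Diff^1_m(M)$ contains a non-empty open set of maps $g$ which have an invariant set of positive volume that is thin along $H^g$.
\end{prop}

\begin{proof}
The assumption on the exponents gives $\Lambda^+(f,H)=\Lambda(f,E_3)$. By ergodicity, $f$ has non-periodic points. Let $\V$ be an open neighborhood of $f$ contained in the set $\U$ of Theorem~\ref{thm.criterion}. Let $\eps$ be given by Theorem~\ref{thm.perturb} for $\V$, and then let $\sigma$ be given by Theorem~\ref{thm.criterion} for $\eps$. The set
$$\{g\in\V:\ d_{C^0}(f,g)<\sigma,\ \ \Lambda(g,E_3^g)>\Lambda(f,E_3)+\eps\}$$
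is open. It is non-empty by Theorem~\ref{thm.perturb}, and Theorem~\ref{thm.criterion} applies to each of its elements.
\end{proof}

For $*\in\{c,cs,cu\}$, let $\cO^*$ be the interior of the set of $g\in\PH^1_m(M)$ that have an invariant set of positive volume which is thin along their bundle $E^*$. Let $\cN^{cs}$ be the open set of $g\in\PH^1_m(M)$ such that $\int\log\|Dg^n|_{E^c}\|\,dm<0$ for some $n\geq1$. Define $\cN^{cu}$ in the same way with $g^{-n}$. By the subadditive ergodic theorem, an ergodic map belongs to $\cN^{cs}$ exactly when all its center exponents are negative, and to $\cN^{cu}$ exactly when they are all positive. Let us show that the open set
$$\cO=\cO^c\cap(\cO^{cs}\cup\cN^{cs})\cap(\cO^{cu}\cup\cN^{cu})$$
is dense in $\PH^1_m(M)$. It suffices to see that every $f\in\cR\cap\PH^1_m(M)$ lies in the closure of each of the three open sets being intersected.

By Theorem~\ref{thm.ACW}, such an $f$ is ergodic and has a splitting $E^-\oplus E^+$. Put $E^{c\pm}=E^c\cap E^\pm$. The signs of the exponents force $E^s\cap E^+=E^u\cap E^-=0$, so the common refinement of the two splittings is
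$$TM=E^s\oplus E^{c-}\oplus E^{c+}\oplus E^u .$$
Suppose that $E^{c+}\neq0$. Applying Proposition~\ref{prop.local} to
$$(E_1,E_2,E_3,E_4)=(E^s,\,E^{c-},\,E^{c+},\,E^u)\qquad\text{and to}\qquad(0,\,E^s\oplus E^{c-},\,E^{c+},\,E^u)$$
shows that $f$ is in the closure of $\cO^c$ and in that of $\cO^{cs}$. If instead $E^{c+}=0$, then $f\in\cN^{cs}$.

Inversion is a homeomorphism of $\Diff^1_m(M)$, so we can argue likewise with $f^{-1}$. If $E^{c-}\neq0$, then $f$ is in the closures of $\cO^c$ and $\cO^{cu}$. If $E^{c-}=0$, then $f\in\cN^{cu}$. The bundles $E^{c-}$ and $E^{c+}$ are not both zero, and so $\cO$ is dense.

For an ergodic map, invariant sets of positive volume have full volume. Therefore every ergodic $g\in\cO$ satisfies conclusions (1) and (2). When $r=1$, this applies to the residual set $\cO\cap\cR$. When $r>1$, the first part of Theorem~\ref{thm.smooth} shows that $\cO\cap\PH^r_m(M)$ is open and dense in $\PH^r_m(M)$. We intersect it with the open and dense set of ergodic maps given by the second part. Theorem A is proved. \qed

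\subsection{The conservative and $C^1$ assumptions}\label{ss.assumptions}

Invariance of the volume cannot be dropped: Viana and Yang \cite{VY13} showed that absolute continuity of the center foliation can be robust among dissipative systems. The exception in item (2) is also needed. When all center exponents of a $C^2$ map are negative, $E^{cs}$ is tangent to the Pesin stable manifolds, which form an absolutely continuous family. Nor can the drop in dimension be improved to atomicity of the conditional measures, in view of the stable examples in \cite{VY17}.

The $C^1$ topology enters twice. It is needed in the theorems of \cite{ACW16,ACW21}, and it is needed in Theorem~\ref{thm.perturb}, whose perturbations have second derivatives that blow up as $\sigma\to0$. Our argument therefore leaves open whether pathological center bundles are $C^r$-dense for $r>1$. It also leaves open the analogous question for symplectomorphisms.

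\section{Middle bundles of dominated splittings}\label{s.dominated}

Uniform contraction and expansion played no part in Proposition~\ref{prop.local}. So the failure of absolute continuity is not special to center bundles.

\begin{thmAp}
For every $r\geq1$ there is a $C^1$-open and $C^1$-dense set of maps $g\in\Diff^r_m(M)$ with the following property. If $TM=G_1\oplus G_2\oplus G_3$ is a dominated splitting of $g$ into non-zero bundles, then:
\begin{enumerate}
\item Some invariant set of positive volume is thin along $G_2$. In particular, no foliation tangent to $G_2$ is absolutely continuous.
\item If $g$ is ergodic, then $G_2$ is pathological.
\end{enumerate}
\end{thmAp}

\begin{proof}
Item (2) follows from item (1). By Theorem~\ref{thm.smooth}, it is enough to treat $r=1$. Fix the dimensions of the three bundles, and let $\mathcal D$ be the open set of maps having a dominated splitting with these dimensions. Let $\cO\subset\mathcal D$ be the interior of the set where this splitting satisfies (1).

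Take $f\in\mathcal D\cap\cR$. It is ergodic, and $G_2=(G_2\cap E^-)\oplus(G_2\cap E^+)$. If $G_2\cap E^+\neq0$, Proposition~\ref{prop.local} applies to
$$(E_1,E_2,E_3,E_4)=(G_1,\ G_2\cap E^-,\ G_2\cap E^+,\ G_3).$$
Otherwise it applies to $f^{-1}$ with the bundles $(G_3,0,G_2,G_1)$. In both cases $f$ lies in the closure of $\cO$. Hence $\cO\cup(\Diff^1_m(M)\setminus\overline{\mathcal D})$ is open and dense. The intersection of these sets over the finitely many choices of dimensions has the required property.
\end{proof}

Volume preserving $C^2$ Anosov diffeomorphisms are ergodic. So for a $C^1$-open and dense set of them, in any dimension, the volume has singular conditional measures along every weak stable, weak unstable or intermediate foliation tangent to such a middle bundle.

\appendix

\section{A result on perturbations of Lyapunov exponents}\label{appendix}

We now prove Theorem~\ref{thm.perturb}. The local model, and the use of long return times to control its effect, are those of Baraviera and Bonatti \cite{BB03}, who built on \cite{SW00}. We fill one fixed cube with many small copies of the model. The gain is then proportional to the volume of the cube, while the displacement is bounded by the size of a copy.

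Let $d=\dim M$ and let $p$ be a non-periodic point. Take a smooth chart that sends $p$ to the origin, $m$ to Lebesgue measure, and each $E_i(p)$ to a coordinate subspace $R_i\subset\RR^d$. We identify a neighborhood of $p$ with its image. Let $s$ be one of the coordinates of $R_3$ and $t$ one of the coordinates of $R_4$. For a matrix $A$ and a coordinate subspace $R$, write $\det_RA$ for the principal minor of $A$ corresponding to $R$.

\begin{lemma}\label{lem.model}
There are smooth volume preserving diffeomorphisms $h_0$ of $\RR^d$, supported in $(0,1)^d$ and arbitrarily $C^1$-close to the identity, such that
$$\det\nolimits_{R_3\oplus R_4}Dh_0\equiv1\qquad\text{and}\qquad I:=-\int_{[0,1]^d}\log\det\nolimits_{R_4}Dh_0\,dx>0 .$$
\end{lemma}

\begin{proof}
Let $\Psi$ be a non-zero smooth function with compact support in $(0,1)^d$. Let $h_0$ be the map at a small positive time of the flow of the divergence-free field $(\partial_t\Psi)\,\partial_s-(\partial_s\Psi)\,\partial_t$. Only the coordinates $s$ and $t$ are changed by $h_0$. Hence $\det_{R_3\oplus R_4}Dh_0=\det Dh_0=1$, and $\det_{R_4}Dh_0$ equals the positive function $b=\partial_t(t\circ h_0)$.

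Integrating first in $t$ gives $\int_{[0,1]^d}b=1$. Since $\partial_s\Psi\not\equiv0$ and the time is small, $t\circ h_0\not\equiv t$, and so $b\not\equiv1$. Strict concavity of the logarithm gives $\int\log b<0$.
\end{proof}

Given a small $\tau>0$ and an integer $n\geq1$, divide the cube $B=[0,\tau]^d$ into $n^d$ equal cubes. Let $h$ act on each of them as the conjugate of $h_0$ by a homothety and a translation, and as the identity outside $B$. Put
$$g=f\circ h\in\Diff^1_m(M).$$
In the chart, $Dh$ takes the same values as $Dh_0$.

We will work with the two dominated splittings $TM=P\oplus Q$ given by
$$(P,Q)=(E_1\oplus E_2\oplus E_3,\ E_4)\qquad\text{and}\qquad(P,Q)=(E_1\oplus E_2,\ E_3\oplus E_4).$$
Shrink $\V$ so that, in both cases and for every map in $\V$, the continuation of $Q$ is the graph of a bundle map $Q\to P$ of norm at most $1$. Fix $h_0$ so close to the identity that $g\in\V$ for all small $\tau$ and all $n$.

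\begin{lemma}\label{lem.effect}
Let $(P,Q)$ be one of these splittings, and let $R$ be the coordinate subspace $Q(p)$. Then, as $\tau\to0$ and uniformly in $n$,
$$\Lambda(g,Q^g)-\Lambda(f,Q)=m(B)\Big(\int_{[0,1]^d}\log\det\nolimits_RDh_0\,dx+o(1)\Big).$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto $Q$ along $P$, and let $\iota_x\colon Q(x)\to Q^g(x)$ be the inverse of $\Pi|_{Q^g(x)}$. Since $\Pi$ commutes with $Df$,
$$\iota_{g(x)}^{-1}\circ D_xg\circ\iota_x=Df|_{Q(h(x))}\circ\big(\Pi\circ D_xh\circ\iota_x\big).$$
Take logarithms of Jacobians and integrate. The contributions of $\iota_x$ and $\iota_{g(x)}^{-1}$ on the left cancel, because $g$ preserves $m$. The first factor on the right contributes $\Lambda(f,Q)$, because $h$ preserves $m$. The second factor is the identity for $x\notin B$. Thus
\begin{equation}\label{eq.difference}
\Lambda(g,Q^g)-\Lambda(f,Q)=\int_B\log\Jac\big(\Pi\circ D_xh\circ\iota_x\big)\,dm(x).
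\end{equation}

As $p$ is not periodic, there are integers $T=T(\tau)$, tending to infinity as $\tau\to0$, such that $f^{-j}(B)\cap B=\emptyset$ for $1\leq j\leq T$. For $x\in B$, the maps $f$ and $g$ coincide near each of the points $f^{-1}(x),\dots,f^{-T}(x)$. Therefore
$$Q^g(x)=Df^T\big(Q^g(f^{-T}x)\big).$$
By domination and our choice of $\V$, the angle between $Q^g(x)$ and $Q(x)$ tends to zero with $\tau$, uniformly in $x\in B$ and in $n$.

Moreover, $x$ and $h(x)$ both lie in $B$. On $B$, the bundles $P$ and $Q$ and the Riemannian metric converge uniformly to their values at $p$. The matrices $D_xh$ range over a fixed compact set on which $\det_R$ is positive. So the integrand in \eqref{eq.difference} equals $\log\det_RD_xh+o(1)$, uniformly in $x$ and $n$. Finally, the average of $\log\det_RDh$ over each small cube equals the average of $\log\det_RDh_0$ over $[0,1]^d$.
\end{proof}

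\begin{proof}[Proof of Theorem \ref{thm.perturb}]
We have $\Lambda(g,E_3^g)=\Lambda(g,E_3^g\oplus E_4^g)-\Lambda(g,E_4^g)$, and likewise for $f$. Lemmas~\ref{lem.model} and~\ref{lem.effect} give
$$\Lambda(g,E_3^g)-\Lambda(f,E_3)=m(B)\,\big(I+o(1)\big),$$
uniformly in $n$. Fix $\tau$ so small that the last factor exceeds $I/2$ for all $n$, and set $\eps=m(B)I/2$. The map $h$ moves points by at most $\sqrt d\,\tau/n$ in the chart. So, given $\sigma>0$, we have $d_{C^0}(f,g)<\sigma$ for all large $n$.
\end{proof}

\begin{thebibliography}{ACW21}

\bibitem[Av10]{Av10} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. 205 (2010), 5--18.

\bibitem[ACW16]{ACW16} A. Avila, S. Crovisier and A. Wilkinson, \emph{Diffeomorphisms with positive metric entropy}, Publ. Math. Inst. Hautes \'Etudes Sci. 124 (2016), 319--347.

\bibitem[ACW21]{ACW21} A. Avila, S. Crovisier and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021), 107496.

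\bibitem[AVW15]{AVW15} A. Avila, M. Viana and A. Wilkinson, \emph{Absolute continuity, Lyapunov exponents and rigidity I: geodesic flows}, J. Eur. Math. Soc. 17 (2015), 1435--1462.

\bibitem[AVW22]{AVW22} A. Avila, M. Viana and A. Wilkinson, \emph{Absolute continuity, Lyapunov exponents and rigidity II: systems with compact center leaves}, Ergodic Theory Dynam. Systems 42 (2022), 437--490.

\bibitem[BB03]{BB03} A. Baraviera and C. Bonatti, \emph{Removing zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 23 (2003), 1655--1670.

\bibitem[BDV05]{BDV05} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Encyclopaedia Math. Sci. 102, Springer, 2005.

\bibitem[EMP24]{EMP24} M. Espitia, S. Martinchich and R. Potrie, \emph{Quasi-isometric center action in dimension 3}, arXiv:2411.10875.

\bibitem[Go12]{Go12} A. Gogolev, \emph{How typical are pathological foliations in partially hyperbolic dynamics: an example}, Israel J. Math. 187 (2012), 493--507.

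\bibitem[HP07]{HP07} M. Hirayama and Ya. Pesin, \emph{Non-absolutely continuous foliations}, Israel J. Math. 160 (2007), 173--187.

\bibitem[Ma81]{Ma81} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981), 95--102.

\bibitem[Mi97]{Mi97} J. Milnor, \emph{Fubini foiled: Katok's paradoxical example in measure theory}, Math. Intelligencer 19 (1997), no. 2, 30--32.

\bibitem[Ru78]{Ru78} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978), 83--87.

\bibitem[RW01]{RW01} D. Ruelle and A. Wilkinson, \emph{Absolutely singular dynamical foliations}, Comm. Math. Phys. 219 (2001), 481--487.

\bibitem[SX09]{SX09} R. Saghin and Z. Xia, \emph{Geometric expansion, Lyapunov exponents and foliations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 689--704.

\bibitem[SW00]{SW00} M. Shub and A. Wilkinson, \emph{Pathological foliations and removable zero exponents}, Invent. Math. 139 (2000), 495--508.

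\bibitem[VY13]{VY13} M. Viana and J. Yang, \emph{Physical measures and absolute continuity for one-dimensional center direction}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 845--877.

\bibitem[VY17]{VY17} M. Viana and J. Yang, \emph{Measure-theoretical properties of center foliations}, in Modern theory of dynamical systems, Contemp. Math. 692, Amer. Math. Soc., 2017; arXiv:1603.03609.

\bibitem[Ya21]{Ya21} J. Yang, \emph{Entropy along expanding foliations}, Adv. Math. 389 (2021), 107893.

\end{thebibliography}

\end{document}
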